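\documentclass[reqno]{amsart}
\usepackage{amssymb,amsthm,mathtools}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\U}{\mathbf U}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\la}{\lessapprox}
\newcommand{\sS}{\varsigma_{\mathrm S}}
\newcommand{\sM}{\varsigma_{\mathrm M}}
\newcommand{\sW}{\varsigma_{\mathrm W}}

\begin{document}

\title[Schr\"odinger groups and multipliers on $N_{4,2}$]{Sharp $L^p$ estimates for Schr\"odinger groups and spectral multipliers on powers of the free group $N_{4,2}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be the sub-Laplacian on a direct power of the free two-step nilpotent Lie group on four generators. For every $1<p<\infty$ we find the critical loss of derivatives of $e^{itL}$ on $L^p$ and the critical order in the $L^p$ Mikhlin--H\"ormander theorem. Both take the Euclidean value exactly when $3/2\le p\le 3$. Outside this interval they differ, and we also find the critical loss for the wave equation. It follows that the Mikhlin--H\"ormander threshold is not additive under direct products. The proof combines kernel estimates on caps in the center with decoupling for the cone on which the group structure degenerates.
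\end{abstract}

\maketitle

\section{Introduction}

Let $\Delta$ be the Laplacian on $\R^d$, and write
\[
\vt=\vt(p)=|1/p-1/2|.
\]
Two basic $L^p$ problems for $\Delta$ have the critical exponent $d\vt$. The operator $e^{-i\Delta}(1-\Delta)^{-s}$ is bounded on $L^p$ for $s>d\vt$ and unbounded for $s<d\vt$ \cite{Mi81}. Likewise, for $1<p<\infty$, the condition
\[
\|F\|_{L^\infty_{s,\mathrm{sloc}}}=\sup_{\lambda>0}\|\eta\,F(\lambda\,\cdot)\|_{L^\infty_s(\R)}<\infty
\]
makes $F(-\Delta)$ bounded on $L^p$ if $s>d\vt$ \cite{CT77}, but not if $s<d\vt$. Here $0\ne\eta\in C_c^\infty(\R^+)$, and $L^\infty_s$ is the $L^\infty$ Sobolev space of order $s$. The wave equation loses only $(d-1)\vt$ derivatives \cite{Mi80,Pe80}.

Now let $L$ be a homogeneous sub-Laplacian on a stratified Lie group of topological dimension $d$ and homogeneous dimension $Q$.

\begin{definition}
The \emph{Schr\"odinger}, \emph{wave} and \emph{multiplier thresholds} $\sS(p)$, $\sW(p)$ and $\sM(p)$ are the infima of those $s\ge0$ for which, respectively,
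\begin{itemize}
\item $e^{iL}(1+L)^{-s}$ is bounded on $L^p$,
\item $e^{i\sqrt L}(1+L)^{-s/2}$ is bounded on $L^p$,
\item $\|F(L)\|_{p\to p}\le C\|F\|_{L^\infty_{s,\mathrm{sloc}}}$ for all bounded Borel functions $F$.
\end{itemize}
The first two are considered for $1\le p<\infty$ and the third for $1<p<\infty$.
\end{definition}

The theorem of Christ \cite{Ch91} and Mauceri--Meda \cite{MaMe90} gives $\sM(p)\le Q\vt$. In the other direction, Martini and M\"uller \cite{MM16} used the Schr\"odinger group to bound $\sM$ from below on two-step groups. Martini, M\"uller and Nicolussi Golo \cite{MMN23} proved $\sM(p)\ge d\vt$ for all sub-Laplacians and asked whether equality holds.

By interpolation, equality holds whenever there is a Mikhlin--H\"ormander theorem of every order $s>d/2$. This covers Heisenberg type groups \cite{MS94,He93}, the free group $N_{3,2}$ \cite{MM13}, and all two-step groups with $d\le7$ \cite{MM14}. Stronger results, with $L^2$ Sobolev conditions of order $s>d\vt$, are known in restricted ranges of $p$; see \cite{Ni25,MNSS26}.

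Very recently, Yang \cite{Ya26} constructed two-step groups on which $\sup_p\sM(p)>d/2$, and computed this supremum. Thus equality can fail for $p$ close to $1$. His results do not determine $\sM(p)$ for fixed $p$, or the range of $p$ in which the Euclidean value survives. They also leave open whether the Schr\"odinger group still detects the multiplier threshold.

We answer these questions for the free two-step group $N_{4,2}$ on four generators and all its direct powers.

\begin{theorem}\label{thm:main}
Let $n\ge1$, and let $L=L_1+\dots+L_n$ be the sum of the sub-Laplacians of the factors of $(N_{4,2})^n$, so that $d=10n$. Put $e(p)=\max\{3\vt-\frac12,0\}$.
\begin{enumerate}
\item For $1\le p<\infty$,
\[
\sS(p)=d\vt+\frac n2\,e(p).
\]
\item For $1<p<\infty$,
\[
\sM(p)=d\vt+\frac{n+1}2\,e(p).
\]
\item For $1\le p\le 3/2$ and for $3\le p<\infty$,
\[
\sW(p)=d\vt+\frac{n+1}2\,e(p).
\]
\end{enumerate}
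\end{theorem}

Since $e(p)=0$ precisely for $3/2\le p\le3$, this is the exact range in which the question of \cite{MMN23} has a positive answer on these groups. Outside it we have $\sS(p)<\sM(p)=\sW(p)$, whereas $\sW(p)<\sM(p)=\sS(p)$ on $\R^d$. We do not treat the critical exponents themselves, and we do not determine $\sW(p)$ for $3/2<p<3$.

On a two-step group $G$, the number $\varsigma(G)=\sup_p\sM(p)$ is also the threshold for weak type $(1,1)$ under H\"ormander's $L^2$ condition \cite[Theorem~1.1]{Ya26}. It is natural to regard $2\varsigma(G)$ as a dimension. However, it is not additive.

\begin{corollary}
We have $\varsigma((N_{4,2})^n)=(11n+1)/2$. In particular, $\varsigma(G\times G)<2\varsigma(G)$ for $G=N_{4,2}$.
\end{corollary}

In the proof we split the central frequency into caps on which the spectral projections of the commutator matrix are almost constant, and we localize the kernel of each cap separately. This technique is due to Niedorf \cite{Ni25}, who used it for matrices of constant rank. On $N_{4,2}$ the rank drops along a cone. We sum the caps by the Bourgain--Demeter decoupling inequality \cite{BD17}, in the manner of Wolff \cite{Wo00}; its critical exponent for this cone is $3$. The gap between $\sS$ and $\sM$ comes from the Landau levels. They confine the Schr\"odinger kernel to thin shells, which move with time.

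\subsection*{Structure of the paper}
Section~\ref{sec:prelim} describes $N_{4,2}$ and its heat kernel. Section~\ref{sec:caps} introduces the caps. In Section~\ref{sec:reduction} the upper bounds are reduced to two dyadic estimates. The kernels are localized in Section~\ref{sec:local}, and the dyadic estimates are proved in Section~\ref{sec:proof}. Section~\ref{sec:lower} contains the lower bounds.

\subsection*{Notation}
We use $\lesssim$ and $\sim$ for inequalities up to constants. Throughout, $R$ is a large dyadic number and $\eps>0$ is arbitrarily small. We write $A\la B$, or $A=O^*(B)$, if $|A|\le C_\eps R^{C\eps}B$ with $C$ independent of $\eps$. A quantity is \emph{negligible} if it is $O(R^{-M})$ for every $M$.

\section{Preliminaries}\label{sec:prelim}

\subsection{The group $N_{4,2}$}
Identify $\R^4$ with the quaternions and $\R^3$ with the imaginary quaternions. For $\mu=(\mu_+,\mu_-)\in\R^3\times\R^3$ let
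\[
J_\mu x=\mu_+x+x\mu_-.
\]
The map $\mu\mapsto J_\mu$ is a linear isomorphism onto the skew-symmetric $4\times4$ matrices. The group $N_{4,2}$ is $\R^4\times\R^6$ with the product
\[
(x,u)(x',u')=(x+x',u+u'+\tfrac12[x,x']),\qquad \langle\mu,[x,x']\rangle=\langle J_\mu x,x'\rangle .
\]
Its sub-Laplacian is $L=-(X_1^2+\dots+X_4^2)$, where $X_j$ is the left-invariant vector field equal to $\partial_{x_j}$ at the origin.

Put $f^\mu(x)=\int f(x,u)e^{-i\langle\mu,u\rangle}du$ and $\U=-i\nabla_u$. Then $(Lf)^\mu=L^\mu f^\mu$, where $L^\mu$ is a twisted Laplacian. The Fourier multipliers $\chi(\U)$ commute with $L$.

The following standard facts hold on every stratified group. The norm $\|F(\lambda L)\|_{p\to p}$ does not depend on $\lambda>0$, and it is the same for $p$ and $p'$. The heat semigroup is bounded analytic on $L^p$ for $1\le p<\infty$. The convolution kernel of $F(L)$ is a Schwartz function which depends continuously on $F\in\mathcal S(\R)$ \cite{Hu84}.

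\subsection{Spectral analysis of the matrices $J_\mu$}
Let
\[
a=|\mu_+|+|\mu_-|,\qquad b=|\mu_+|-|\mu_-|,\qquad \omega_\pm=\mu_\pm/|\mu_\pm|,
\]
and $\omega=(\omega_+,\omega_-)\in S^2\times S^2$. The map $\Omega x=-\omega_+x\omega_-$ is a symmetric involution of trace zero. Hence $P_1=(1+\Omega)/2$ and $P_2=(1-\Omega)/2$ are orthogonal projections of rank two, and
\[
-J_\mu^2=|\mu_+|^2+|\mu_-|^2+2|\mu_+||\mu_-|\,\Omega=a^2P_1+b^2P_2 .
\]
So $J_\mu$ is singular exactly on the cone $b=0$. The spectrum of $L^\mu$ lies in $[a,\infty)$. Lebesgue measure $d\mu$ is a constant multiple of $(a^2-b^2)^2\,da\,db\,d\omega$.

\subsection{The heat kernel at complex times}
For a skew-symmetric matrix $J$ of size $2l$, put $A=iJ$ and
\begin{gather*}
D=\frac{\sinh\zeta A}{A},\qquad C=\cosh(\zeta A)D^{-1},\\
\Gamma(\zeta,J,x)=(4\pi)^{-l}(\det D)^{-1/2}e^{-x^\intercal Cx/4}.
\end{gather*}
The matrices $D$ and $C$ are symmetric. Let $p_t$ be the kernel of $e^{-(1-it)L}$ on $N_{4,2}$. Mehler's formula \cite[Proposition~4]{MM16}, \cite[Lemma~2.1]{Ya26} states that
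\begin{equation}\label{eq:mehler}
p_t^\mu(x)=\Gamma(1-it,J_\mu,x)=m(a,ta,|P_1x|^2)\,m(b,tb,|P_2x|^2),
\end{equation}
where
\[
m(c,\tau,s)=\frac{c}{4\pi\sinh(c-i\tau)}\exp\Big(-\frac c4\coth(c-i\tau)\,s\Big).
\]
The next lemma is a frequency localized version of the estimates in \cite[Section~2.1]{Ya26}.

\begin{lemma}\label{lem:stable}
Let $1\lesssim\rho\lesssim T$, $|t|\lesssim T$ and $\zeta=1-it$. Let $J$ be real and skew-symmetric, and assume that $\min\{T,1/c\}\sim\rho$ for each singular value $c$ of $J$. Then, for real $x$,
\begin{equation}\label{eq:real}
\|D^{-1}\|\le1,\qquad\|D\|\lesssim\rho,\qquad \operatorname{Re}x^\intercal Cx\ge|D^{-1}x|^2 .
\end{equation}
Let $\kappa>0$ be small, let $|\zeta'-\zeta|\le\kappa$, and let $J'$ be complex and skew-symmetric with $\|J'-J\|\le\kappa/(T\rho)$. Then the corresponding matrices satisfy
\begin{equation}\label{eq:complex}
\|D'-D\|\lesssim\kappa,\qquad |x^\intercal(C'-C)x|\lesssim\kappa|D^{-1}x|^2 .
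\end{equation}
Consequently $\Gamma(\zeta',J',x)$ is holomorphic in this region and is $O(e^{-|D^{-1}x|^2/8})$.
\end{lemma}

\begin{proof}
On an invariant plane with singular value $c\lesssim1/\rho$, the matrices $D$ and $C$ are scalars with
\[
|D|^2=\frac{\sinh^2c+\sin^2tc}{c^2},\qquad \operatorname{Re}C=\frac{\sinh2c}{2c}\,|D|^{-2}.
\]
This gives \eqref{eq:real}.

Since $A$ is Hermitian and bounded, $\|e^{s\zeta A}\|\lesssim1$ for $|s|\le1$. As $\|\zeta'A'-\zeta A\|\lesssim\kappa/\rho$, Duhamel's formula gives $\|e^{s\zeta'A'}-e^{s\zeta A}\|\lesssim\kappa/\rho$. If $\rho\gtrsim T$, the first bound in \eqref{eq:complex} follows from $D=\zeta\int_0^1\cosh(s\zeta A)\,ds$. Otherwise $\|A^{-1}\|\lesssim\rho$ and $\|A'^{-1}-A^{-1}\|\lesssim\kappa$, and it follows from $D=A^{-1}\sinh\zeta A$.

In particular $|D'^{-1}x|\le2|D^{-1}x|$. Finally,
\[
C'-C=D^{-1}\big[D(\cosh\zeta'A'-\cosh\zeta A)+\cosh(\zeta A)(D-D')\big]D'^{-1},
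\]
and the bracket has norm $O(\kappa)$.
\end{proof}

\section{Decoupling estimates on caps}\label{sec:caps}

\subsection{A decomposition into caps}
Fix $\chi\in C_c^\infty(\R^6)$ with $\chi=1$ where $a\le4$. Split $\chi$ smoothly into parts supported where $|\mu|\sim1/\rho$, with $\rho$ dyadic and $1\lesssim\rho<R$, and one part supported where $|\mu|\lesssim1/R$. For the last part we put $\rho=R$.

For $\rho<R$, use a smooth function of $b/a$ to separate the regions $|b|\ge a/8$ and $|b|\le a/4$. The parts in the first region, and the part with $\rho=R$, are the \emph{regular blocks}. For them we put $r=\rho$.

In the second region, split further according to $|b|\sim1/r$, with $r$ dyadic and $\rho\lesssim r<R$, or $|b|\lesssim1/R$, in which case $r=R$. These parts are the \emph{singular blocks}. Altogether there are $O(\log^2R)$ blocks.

Finally, we cut each singular block by a partition of unity in $\omega$, at a scale which is a small constant times
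\[
\delta=(\rho/r)^{1/2}.
\]
The resulting functions $\chi_\theta$ are called \emph{caps}. A regular block counts as one cap. In all cases the number $N$ of caps in a block and their size satisfy
\begin{equation}\label{eq:count}
N\sim(r/\rho)^2,\qquad|\operatorname{supp}\chi_\theta|\lesssim(\rho r)^{-3}.
\end{equation}

Near a direction $\omega^0$ we use the linear coordinates $(\alpha,\beta,\mu')$ given by
\begin{equation}\label{eq:coord}
\mu_\pm=\tfrac12(\alpha\pm\beta)\omega^0_\pm+\mu'_\pm,\qquad\mu'_\pm\perp\omega_\pm^0.
\end{equation}
If $\alpha\pm\beta\sim1/\rho$ and $\rho|\mu'|$ is small, then $|\mu_\pm|^2=\frac14(\alpha\pm\beta)^2+|\mu_\pm'|^2$ gives
\begin{equation}\label{eq:taylor}
|a-\alpha|+|b-\beta|\lesssim\rho|\mu'|^2,\qquad|\omega-\omega^0|\lesssim\rho|\mu'| .
\end{equation}
The functions $a,b,\omega$ extend holomorphically, with the same bounds, to a complex neighborhood whose radius is a small constant times $1/\rho$.

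It follows that a singular cap is a bump function adapted to a box
\[
|\alpha|\lesssim1/\rho,\qquad |\beta|\lesssim1/r,\qquad |\mu'|\lesssim(\rho r)^{-1/2}.
\]
Enlarging the cutoffs slightly, we get bump functions $\tilde\chi_\theta$ of the same kind, with bounded overlap and with $\tilde\chi_\theta\chi_\theta=\chi_\theta$. The operators $\tilde\chi_\theta(\U)$ are uniformly bounded on $L^\infty$. For a regular block let $\tilde\chi_\theta=1$.

\subsection{Decoupling}

\begin{lemma}\label{lem:dec}
Let $\theta$ run over the caps of one block. If $g_\theta\in L^3(\R^6)$ has Fourier support in $\operatorname{supp}\chi_\theta$, then
\[
\Big\|\sum_\theta g_\theta\Big\|_3\la N^{1/6}\Big(\sum_\theta\|g_\theta\|_3^3\Big)^{1/3}.
\]
\end{lemma}

\begin{proof}
Let $q$ be a nondegenerate quadratic form on $\R^4$. By \cite[Theorem~1.1]{BD17}, the $\delta^2$-neighborhood of $\{(y,q(y)):|y|\lesssim1\}$ decouples into its $\delta$-caps, in the above $\ell^3L^3$ sense, with constant $C_\eps\delta^{-2/3-\eps}$. We pass to the cone by the iteration of Pramanik and Seeger \cite{PS07}; see also \cite[Section~8]{BD15}.

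After a dilation, a singular block lies within $O(\delta^2)$ of the cone $|\mu_+|=|\mu_-|\sim1$, and its caps have aperture $O(\delta)$. After a finite partition and a linear change of variables, the cone is $y_6=q(y)/y_5$ with $y_5\sim1$, $|y|\lesssim1$ and $q$ of signature $(2,2)$. Take $1/\eps$ to be an integer. At the cost of a factor $\delta^{-2\eps}$, restrict $y_5$ to an interval of length $\delta^{2\eps}$.

A sector $|y/y_5-c|\le\gamma$ is mapped to a sector of aperture one by a linear map which preserves $y_5$ and the cone. If $\gamma\ge\delta^{1-\eps}$, the image of its $\delta^2$-neighborhood is within $O(\delta^{2\eps})$ of a cylinder over a paraboloid. By Fubini's theorem, the sector therefore decouples into sectors of aperture $\gamma\delta^\eps$, with constant $C_\eps\delta^{-\eps(2/3+\eps)}$. After $1/\eps$ steps the total constant is $O^*(\delta^{-2/3})$, and $\delta^{-2/3}\sim N^{1/6}$.
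\end{proof}

\section{Reduction of the upper bounds to dyadic estimates}\label{sec:reduction}

In this section we work on $(N_{4,2})^n$. Let $S_t$ be the $n$-fold tensor power of the operator $e^{-(1-it)L}\chi(\U)$ on $N_{4,2}$.

\begin{theorem}\label{thm:dyadic}
The following estimates hold.
\begin{enumerate}
\item For $|t|\le R$, the kernel of $S_t$ has $L^1$ norm $O^*(R^{11n/2})$.
\item Let $h$ be a complex measure on $[-R,R]$ of total variation $O(R^2)$. Assume that $H(E)=\int e^{itE}dh(t)$ is $O(1)$ for $E\ge0$. Then
\[
\Big\|\int S_t\,dh(t)\Big\|_{3\to3}\la R^{5n/3}.
\]
\end{enumerate}
\end{theorem}

We now deduce the upper bounds in Theorem~\ref{thm:main}. Denote the right-hand sides of its parts (1) and (2) by $s_1$ and $s_2$. Both are piecewise linear in $\vt$. At $\vt=0,\frac16,\frac12$ their values are
\[
s_1:\ 0,\ \tfrac{5n}3,\ \tfrac{11n}2,\qquad\qquad s_2:\ 0,\ \tfrac{5n}3,\ \tfrac{11n+1}2 .
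\]

\subsection{Dyadic spectral multipliers}
Let $F$ be smooth and supported in $[-4,4]$, and write $e^EF(E)=\int h(t)e^{itE}dt$. Since $L^\mu\ge a$ on each factor,
\begin{equation}\label{eq:subord}
F(L)=\int h(t)S_t\,dt .
\end{equation}

Apply Theorem~\ref{thm:dyadic} with a point mass, and interpolate between $L^2$, $L^3$ and $L^\infty$. This gives $\|S_t\|_{p\to p}\lesssim(1+|t|)^{s_1+\eps}$ for $p\ge2$. By \eqref{eq:subord} and duality,
\[
\|e^{iRL}\psi(L)\|_{p\to p}\la R^{s_1}
\]
for all $p$, uniformly for $\psi$ in bounded subsets of $C_c^\infty([-4,4])$. Up to a dilation, the part of $e^{iL}(1+L)^{-s}$ with $L\sim R$ is $R^{-s}$ times such an operator. Summing over $R$ gives $\sS(p)\le s_1$.

Next, let $\mathcal F_R$ be the class of functions $F$ supported in $[1/4,4]$ with $\|F^{(j)}\|_\infty\le C_jR^j$ for all $j$. For such $F$ we have $\|h\|_2\lesssim1$ and $|h(t)|\lesssim_M(1+|t|/R)^{-M}$. By Theorem~\ref{thm:dyadic}(1), the times $|t|>R^{1+\eps}$ contribute negligibly to \eqref{eq:subord}. The remaining integral has norm $O^*(R^{(11n+1)/2})$ on $L^\infty$, by the Cauchy--Schwarz inequality. It has norm $O^*(R^{5n/3})$ on $L^3$, by Theorem~\ref{thm:dyadic}(2). Hence
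\begin{equation}\label{eq:FR}
\|F(L)\|_{p\to p}\la R^{s_2},\qquad F\in\mathcal F_R,\quad 1\le p\le\infty .
\end{equation}

The part of $e^{i\sqrt E}(1+E)^{-s/2}$ with $\sqrt E\sim R$ is a dilate of a function in $R^{-s}\mathcal F_R$. Near $E=0$, the dyadic parts of $e^{i\sqrt E}-1$ have geometrically decreasing norms. Thus $\sW(p)\le s_2$.

\subsection{Summation over scales}
Suppose that $\|F\|_{L^\infty_{s,\mathrm{sloc}}}\le1$. A dyadic partition of $\R^+$, followed by a Littlewood--Paley decomposition of each part, gives
\[
F=\sum_RR^{-s}\sum_{j\in\mathbb Z}F_{j,R}(2^{-j}\,\cdot),\qquad F_{j,R}\in\mathcal F_R .
\]
So $\sM(p)\le s_2$ follows from duality and the next lemma. Its proof is the argument of Carbery \cite{Ca86} and Seeger \cite{Se88}.

\begin{lemma}
Let $2<p<\infty$, and let $T_j=F_j(2^{-j}L)$ for finitely many $F_j\in\mathcal F_R$. Then $\|\sum_jT_j\|_{p\to p}\la R^{s_2}$.
\end{lemma}

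\begin{proof}
The kernel of $F_j(L)$ and its horizontal gradient are $O(R^{C}(1+|g|)^{-Q-1})$ for some $C$, where $|g|$ is the Carnot--Carath\'eodory norm. Let $\mathcal M$ be the Hardy--Littlewood maximal operator. We estimate the mean oscillation of $\sum T_jf$ on a ball $B\ni g$ of radius $\ell$.

If $2^{j/2}\ell\le R^{-C}$, then $T_jf$ oscillates on $B$ by $O(2^{j/2}\ell R^C\mathcal Mf(g))$. These terms add up to $O(\mathcal Mf(g))$.

For the sum over $2^{j/2}\ell\ge R^C$, split $f$ into its parts on and off $2B$. The first part contributes $O(\mathcal M(|f|^2)(g)^{1/2})$, by the spectral theorem. The second contributes $O(\sum_jR^C(2^{j/2}\ell)^{-1}\mathcal Mf(g))$, which is $O(\mathcal Mf(g))$.

Only $O(\log R)$ values of $j$ remain. Therefore
\[
\Big(\sum_jT_jf\Big)^{\#}\lesssim\mathcal M(|f|^2)^{1/2}+\log R\cdot\mathcal M\big(\sup_j|T_jf|\big).
\]
Choose $\psi\in C_c^\infty(\R^+)$ equal to $1$ on $[1/4,4]$. By \eqref{eq:FR}, and by interpolation between $L^2$ and $L^\infty$,
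\[
\big\|\sup_j|T_jf|\big\|_p^p\la R^{ps_2}\sum_j\|\psi(2^{-j}L)f\|_p^p\lesssim R^{ps_2}\|f\|_p^p .
\]
The Fefferman--Stein inequality for the sharp function completes the proof.
\end{proof}

\section{A localization on both layers}\label{sec:local}

We return to $N_{4,2}$. Let $K_{\theta,t}$ be the kernel of $e^{-(1-it)L}\chi_\theta(\U)$.

\begin{proposition}\label{prop:local}
For each cap $\theta$ and each $|t|\le R$ there is a set $E_{\theta,t}$ outside which $K_{\theta,t}$ has negligible $L^1$ norm. It is contained in a set $E_\theta$ independent of $t$, and
\[
|E_{\theta,t}|\la R^9r\rho^7,\qquad|E_\theta|\la R^{10}r\rho^5 .
\]
\end{proposition}

\subsection{Cells}
Consider a singular block. We cut it by a partition of unity $\kappa_\nu(\omega)$ at a scale which is a small constant times $\rho/R$, and call the parts \emph{cells}. Since $\rho/R\lesssim\delta$, each cap meets
\begin{equation}\label{eq:cells}
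O\big((\delta R/\rho)^4\big)=O\big(R^4(\rho r)^{-2}\big)
\end{equation}
cells.

Fix a cell with central direction $\omega^0$, and let $P_1^0$ be the value of $P_1$ at $\omega^0$. In the coordinates \eqref{eq:coord} we have $|\mu'|\lesssim1/R$ on the cell. The dual coordinates are given by
\begin{equation}\label{eq:dual}
u_\pm=(u_a\pm u_b)\omega_\pm^0+u'_\pm,\qquad u_\pm'\perp\omega^0_\pm,
\end{equation}
so that $\langle\mu,u\rangle=\alpha u_a+\beta u_b+\langle\mu',u'\rangle$.

By \eqref{eq:mehler} we have $p_t^\mu(x)=\Phi_0(\mu,t\alpha,x)$, where
\[
\Phi_0(\mu,\tau,x)=m\big(a,\tau+t(a-\alpha),|P_1x|^2\big)\,m\big(b,tb,|P_2x|^2\big).
\]
This function is $2\pi$-periodic in $\tau$. Its Fourier series is the expansion into the Landau levels of the first plane.

\begin{lemma}\label{lem:amp}
On the cell, $\Phi=\Phi_0$ satisfies, for some $c>0$,
\begin{equation}\label{eq:amp}
|\partial_\tau^{j_1}\partial_\alpha^{j_2}\partial_\beta^{j_3}\partial_{\mu'}^{\gamma}\Phi|
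\lesssim\rho^{j_1+2j_2}(Rr)^{j_3}(R\rho)^{|\gamma|}\,e^{-c|P_1^0x|^2/\rho^2-c|x|^2/r^2}.
\end{equation}
The same holds for $\Phi=\Phi_0\chi_\theta\kappa_\nu$.
\end{lemma}

\begin{proof}
Around a real point $(\tau,\alpha,\beta,\mu')$, consider the complex polydisc with radii
\[
\kappa/\rho,\qquad\kappa/\rho^2,\qquad\kappa/(Rr),\qquad\kappa/(R\rho),
\]
where $\kappa$ is small. By \eqref{eq:taylor}, the functions $a-\alpha$ and $b-\beta$ are $O(\rho/R^2)$, and $\omega-\omega^0$ is $O(\rho/R)$, on a polydisc in $(\alpha,\beta,\mu')$ with radii comparable to $1/\rho$, $1/\rho$, $1/R$. Our radii are smaller by a factor $O(\kappa/\rho)$. By Cauchy's estimates, on our polydisc
\begin{equation}\label{eq:var}
a-\alpha\text{ and }b-\beta\text{ vary by }O(\kappa/R^2),\qquad\omega\text{ varies by }O(\kappa/R).
\end{equation}

Put $x_j=P_jx$ at the real point, and first keep the last arguments $|x_j|^2$ of $m$ fixed. The second factor of $\Phi_0$ is covered by Lemma~\ref{lem:stable} in the plane, with $(T,\rho)$ replaced by $(R,r)$. The first factor is the planar kernel $\Gamma$ at the time $\zeta=1-i\tilde\tau/a$, where $\tilde\tau=\tau+t(a-\alpha)$. By periodicity we may assume that $|\tilde\tau|\le\pi$ at the real point. Then $\zeta$ varies by $O(\kappa)$ and $a$ by $O(\kappa/\rho^2)$. So Lemma~\ref{lem:stable} applies with $T=\rho$.

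Let $D_1$ and $D_2$ be the moduli of the two scalars $D$ at the real point. Then $1\le D_1\lesssim\rho$ and $1\le D_2\lesssim r$. On the polydisc the prefactors of $m$ are bounded, and the two scalars $C_j$ satisfy
\[
\operatorname{Re}C_j\ge\tfrac12D_j^{-2},\qquad|C_j|\lesssim D_j^{-1}.
\]

It remains to vary $s=x^\intercal P_1x$. The continuation $P_1+Y$ of $P_1$ is idempotent, and $\|Y\|\lesssim\kappa/R$. Idempotency gives $P_1YP_1=-P_1Y^2P_1$ and $P_2YP_2=P_2Y^2P_2$. Therefore $s$ varies by at most a constant times
\begin{equation}\label{eq:vars}
\kappa R^{-1}|x_1||x_2|+\kappa^2R^{-2}|x|^2 .
\end{equation}
The exponent of $\Phi_0$ changes by at most $|C_1|+|C_2|$ times this amount. Since $D_j\lesssim R$, the change is $O(\kappa\sum_j|x_j|^2/D_j^2)$, and it is absorbed by the Gaussian.

Thus $|\Phi_0|\lesssim\exp(-c|x_1|^2/\rho^2-c|x_2|^2/r^2)$ on the polydisc. Moreover $|P_1^0x-x_1|\lesssim\rho|x|/R$ and $\rho\lesssim r\le R$. Cauchy's estimates now give \eqref{eq:amp}. By \eqref{eq:var}, the cutoffs have bounded derivatives at the scale of the polydisc, which proves the last claim.
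\end{proof}

\subsection{Convolution kernels}
Let $\Phi$ be periodic in $\tau$, supported in the cell, and subject to \eqref{eq:amp}. The function with partial Fourier transform $\Phi(\mu,t\alpha,x)$ is $\sum_{k\in\mathbb Z}I_k$, where
\begin{equation}\label{eq:Ik}
I_k(x,u)=(2\pi)^{-7}\int_{\R^6}\int_0^{2\pi}\Phi(\mu,\tau,x)\,e^{ik(t\alpha-\tau)+i\langle\mu,u\rangle}\,d\tau\,d\mu .
\end{equation}
Integration by parts gives $|I_k|\lesssim_M(1+Z_k)^{-M}$, where
\begin{equation}\label{eq:Z}
Z_k=\frac{|k|}\rho+\frac{|P_1^0x|}\rho+\frac{|x|}r+\frac{|u_a+kt|}{\rho^2}+\frac{|u_b|}{Rr}+\frac{|u'|}{R\rho}.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
Let $\theta$ be a singular cap. Define $E_{\theta,t}$ as the union of the sets $\{Z_k\le R^\eps\}$ over all $k$ and all cells meeting $\theta$. By the last estimate, $K_{\theta,t}$ has negligible $L^1$ norm outside this set.

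For one cell, the variables $(x,u_b,u')$ range over a set of measure $O^*(\rho^2r^2\cdot Rr\cdot(R\rho)^4)$. The variable $u_a$ lies in $O^*(\rho)$ intervals of length $O^*(\rho^2)$. Multiplying by \eqref{eq:cells} gives $|E_{\theta,t}|\la R^9r\rho^7$. For all $|t|\le R$, these intervals lie in one interval of length $O^*(R\rho)$. This gives $E_\theta$.

For a regular block, Lemma~\ref{lem:stable} applies to $J_\mu$ with $T=R$. Hence
\[
|\partial_\mu^\gamma(\chi_\theta p_t^\mu)|\lesssim(R\rho)^{|\gamma|}e^{-c|x|^2/\rho^2}.
\]
We take $E_{\theta,t}=E_\theta=\{|x|\le R^\eps\rho,\ |u|\le R^{1+\eps}\rho\}$. This set has measure $O^*(R^6\rho^{10})$, which satisfies both bounds because $r=\rho\le R$.
\end{proof}

\section{Proof of Theorem \ref{thm:dyadic}}\label{sec:proof}

By \eqref{eq:mehler}, $\|p_0^\mu\|_{L^2(\R^4)}\lesssim1$. Since $e^{itL}$ is unitary, Plancherel's theorem and \eqref{eq:count} give
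\begin{equation}\label{eq:L2}
\|K_{\theta,t}\|_2=\|K_{\theta,0}\|_2\lesssim(\rho r)^{-3/2}.
\end{equation}

\subsection{The $L^1$ estimate}
By Proposition~\ref{prop:local} and the Cauchy--Schwarz inequality,
\[
\|K_{\theta,t}\|_1\la(R^9r\rho^7)^{1/2}(\rho r)^{-3/2}=R^{9/2}\rho^2/r .
\]
The sum over the $N\sim(r/\rho)^2$ caps of a block is $O^*(R^{9/2}r)$, and $r\le R$. Summing over the blocks and taking the tensor power proves part (1).

\subsection{The $L^3$ estimate}
It suffices to fix one block in each factor, with parameters $\rho_i,r_i,N_i$. Now let $\theta=(\theta_1,\dots,\theta_n)$ run over the $N=\prod_iN_i$ tuples of caps. Let $T_\theta$ be convolution with
\[
K_\theta=\int\bigotimes_iK_{\theta_i,t}\,dh(t)=H(L)\bigotimes_iK_{\theta_i,0}.
\]
By the first expression, $K_\theta$ has negligible $L^1$ norm outside $\prod_iE_{\theta_i}$. By the second expression and \eqref{eq:L2}, $\|K_\theta\|_2\lesssim\prod_i(\rho_ir_i)^{-3/2}$. Hence
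\[
\|K_\theta\|_1\la\prod_i\big(R^{10}r_i\rho_i^5\big)^{1/2}(\rho_ir_i)^{-3/2}\sim R^{5n}N^{-1/2}.
\]
Since $\|T_\theta\|_{2\to2}\lesssim1$, interpolation between $L^2$ and $L^\infty$ gives
\[
\|T_\theta\|_{3\to3}\la R^{5n/3}N^{-1/6}.
\]

Let $f_\theta=\big(\bigotimes_i\tilde\chi_{\theta_i}(\U)\big)f$, so that $T_\theta f=T_\theta f_\theta$. Interpolation between $L^2$ and $L^\infty$ also gives $\sum_\theta\|f_\theta\|_3^3\lesssim\|f\|_3^3$. We apply Lemma~\ref{lem:dec} in the central variable of each factor in turn, and obtain
\[
\Big\|\sum_\theta T_\theta f\Big\|_3\la N^{1/6}\Big(\sum_\theta\|T_\theta f_\theta\|_3^3\Big)^{1/3}\la R^{5n/3}\|f\|_3 .
\]
This proves part (2).\qed

\section{Proof of the lower bounds}\label{sec:lower}

By duality we may assume that $1\le p\le2$, so $1/p'=\frac12-\vt$. Until Section~\ref{sec:wave} we work on $N_{4,2}$.

For $\rho\ge1$ let $f_\rho$ be the kernel of $e^{-L/2}\chi(\rho\U)$. Young's inequality in the variable $u$ gives
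\begin{equation}\label{eq:input}
\|f_\rho\|_p\lesssim\rho^{-6/p'}=\rho^{6\vt-3}.
\end{equation}
If $\Psi^\mu=0$ for $a>4/\rho$, then $\langle e^{-(1/2-it)L}f_\rho,\Psi\rangle=\langle p_t,\Psi\rangle$. By H\"older's inequality,
\begin{equation}\label{eq:test}
|\langle p_t,\Psi\rangle|\lesssim\|e^{-(1/2-it)L}\|_{p\to p}\,\rho^{6\vt-3}\,\|\Psi\|_2^{1-2\vt}\|\Psi\|_\infty^{2\vt}.
\end{equation}

\subsection{The Euclidean exponent}
We first show that, for large $t$,
\begin{equation}\label{eq:euclid}
\|e^{-(1/2-it)L}\|_{p\to p}\gtrsim t^{10\vt}.
\end{equation}
This is the stationary phase argument of \cite{MM16}. To check the Hessian we use a concavity property, which also appears in \cite{Li21}.

Let $A=iJ_\lambda$ with $\|A\|<\pi$. By \eqref{eq:mehler}, the function $p_t^{\lambda/t}(ty)$ equals $t^{-2}e^{-it\phi(\lambda,y)/4}$ times an amplitude, where $\phi=y^\intercal A\cot(A)\,y$. On compact sets the amplitude has modulus $\sim1$ and bounded derivatives.

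Put $G_j=(1-A/(j\pi))^{-1}$ for integers $j\neq0$. These matrices are positive definite. By the partial fraction expansion of the cotangent, the second derivative of $\phi$ in the direction $B=iJ_{\lambda'}$ is
\[
-2\sum_{j\ne0}(j\pi)^{-2}\langle G_jBG_jy,BG_jy\rangle .
\]
Choose $(\lambda_0,y_0)$ such that $y_0$ is a cyclic vector of $J_{\lambda_0}$. Then the vectors $G_jy_0$ span $\mathbb C^4$, so the Hessian of $\phi$ in $\lambda$ is negative definite at this point.

Let $\Psi^\mu(x)=p_t^\mu(x)\,w_0(t\mu,x/t)$, where $w_0\ge0$ is a bump function supported near $(\lambda_0,y_0)$. Then $\langle p_t,\Psi\rangle\sim\|\Psi\|_2^2\sim t^{-6}$. Stationary phase in $\lambda\in\R^6$ gives $\|\Psi\|_\infty\lesssim t^{-2-6-3}$. Now \eqref{eq:test} with $\rho=t$ proves \eqref{eq:euclid}.

\subsection{Test functions near the cone}
Let $w\in C_c^\infty((1,2))$. Let $\varpi$ be smooth, $\pi$-periodic and supported where $|\sin\tau|\ge1/2$. We take both nonnegative and nonzero. For $1\le\rho\le R^{1/2}$ and $R/2\le t\le R$ define $\Psi_{t,\rho}$ by
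\[
\Psi_{t,\rho}^\mu(x)=p_t^\mu(x)\,\varpi(ta)\,w(\rho a)\,w(Rb)\,w(|P_1x|/\rho)\,w(|x|/R).
\]
On the support we have $tb\in[1/2,2]$ and $|p_t^\mu(x)|\sim(\rho R)^{-1}$. The variables $x$ and $\mu$ range over sets of measure $\sim\rho^2R^2$ and $\sim\rho^{-5}R^{-1}$, respectively. Hence
\begin{equation}\label{eq:mass}
\langle p_t,\Psi_{t,\rho}\rangle\sim\|\Psi_{t,\rho}\|_2^2\sim\rho^{-5}R^{-1}.
\end{equation}

\begin{lemma}\label{lem:sup}
We have
\[
\|\Psi_{t,\rho}\|_\infty\la\rho^{-5}R^{-13/2},\qquad\Big\|\int_{R/2}^R|\Psi_{t,1}|\,dt\Big\|_\infty\la R^{-13/2}.
\]
\end{lemma}

\begin{proof}
For a unit quaternion $g$, the map $(x,u_+,u_-)\mapsto(gx,gu_+g^{-1},u_-)$ preserves $\Psi_{t,\rho}$. So we may assume that $x$ is a positive real number, $x\sim R$. Then
\[
|P_1x|=\tfrac12x\,|\omega_++\omega_-| .
\]

\emph{Step 1: expansion.} Decompose into the cells of Section~\ref{sec:local}, with $r=R$. Write $\varpi(ta)$ as $\varpi(\tau+t(a-\alpha))$ at $\tau=t\alpha$. By \eqref{eq:var} and \eqref{eq:vars}, the new cutoffs preserve \eqref{eq:amp}. Thus $\Psi_{t,\rho}$ is a sum of terms \eqref{eq:Ik}, over all cells and all $k$. Only odd $k$ occur, because $m(a,\tau+\pi,s)=-m(a,\tau,s)$.

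The terms with $Z_k>R^\eps$ have a negligible sum. Fix any other nonzero term. For it,
\begin{equation}\label{eq:apriori}
|k|\la\rho,\qquad|u_a+kt|\la\rho^2,\qquad|u_b|\la R^2,\qquad|u'|\la R\rho,
\end{equation}
and $|\omega_+^0+\omega_-^0|\lesssim\rho/R$. Put $e_0=\omega^0_+$, $V=(u_++u_-)/2$ and $W=(u_+-u_-)/2$. Write $V=ve_0+V'$ with $V'\perp e_0$. By \eqref{eq:dual},
\begin{equation}\label{eq:VW}
|v-u_b|+|V'|+|W|\la R\rho .
\end{equation}

\emph{Step 2: the phase.} For small $z,\xi\in e_0^\perp$, let $e=z+(1-|z|^2)^{1/2}e_0$. Let $\tilde\xi$ be the image of $\xi$ under the rotation which takes $e_0$ to $e$ in their common plane. Then $\tilde\xi\cdot e_0=-z\cdot\xi$ and $\tilde\xi=\xi+O(|z||\xi|)$. The formula
\[
\omega_\pm=\tilde\xi\pm\gamma e,\qquad\gamma=(1-|\xi|^2)^{1/2},
\]
defines smooth coordinates near $(e_0,-e_0)$. On our support $|z|\lesssim\rho/R$, $|\xi|\sim\rho/R$ and $|P_1x|=x|\xi|$. Moreover,
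\[
\langle\mu,u\rangle=a(\tilde\xi\cdot V+\gamma e\cdot W)+b(\tilde\xi\cdot W+\gamma e\cdot V).
\]

Shift $\tau$ in \eqref{eq:Ik} by $t(a-\alpha)$, so that $k(t\alpha-\tau)$ becomes $k(ta-\tau)$. In both factors $m$ we use $\coth(c-i\sigma)=i\cot\sigma+O(c)$, which holds where $|\sin\sigma|\gtrsim1$. By \eqref{eq:VW}, the total phase is
\begin{equation}\label{eq:phase}
a\,\Theta(\xi,\tau)+az\cdot(W-v\xi)-k\tau+\psi(b),
\end{equation}
up to a remainder $O^*(1+\rho^2/R)$, where
\begin{align*}
\Theta(\xi,\tau)&=kt+e_0\cdot W+\xi\cdot V'-\tfrac14x^2|\xi|^2\cot\tau,\\
\psi(b)&=bv-\tfrac14x^2\,b\cot(tb).
\end{align*}
The same bound holds for all derivatives of the remainder in the normalized variables
\[
\rho a,\qquad Raz,\qquad R\xi/\rho,\qquad\tau,\qquad Rb .
\]
These variables range over a bounded set. As $\rho^2\le R$, we may include the remainder in the amplitude.

The factors $m$ have total size $(\rho R)^{-1}$. The Jacobian of $\mu$ in the normalized variables is comparable to $\rho^{-1}R^{-5}$. So $I_k$ is $\rho^{-2}R^{-6}$ times an integral in these variables with phase \eqref{eq:phase}, and each derivative of its amplitude is $O^*(1)$.

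\emph{Step 3: the size of one term.} The first two derivatives of $\sigma\cot\sigma$ do not vanish on $[1/2,2]$. Hence the second derivative of $\psi$ in the variable $Rb$ has size $R$. If $|v|\ll R^2$, so does the first derivative, and the term is negligible. We may therefore assume that $|v|\gtrsim R^2$. By van der Corput's lemma, integration in $Rb$ leaves an amplitude in the other variables all of whose derivatives are $O^*(R^{-1/2})$.

The rest of the phase is linear in $\rho a$ and $Raz$. Let $W'$ be the component of $W$ orthogonal to $e_0$. The integral in these three variables is negligible unless
\[
|W'-v\xi|\la R\qquad\text{and}\qquad|\Theta(\xi,\tau)|\la\rho .
\]
The first condition confines $R\xi/\rho$ to a set of area $O^*(\rho^{-2})$. Since $x^2|\xi|^2\sim\rho^2$, the second confines $\tau$ to a set of length $O^*(\rho^{-1})$. Therefore
\[
|I_k|\la\rho^{-2}R^{-6}\cdot R^{-1/2}\cdot\rho^{-3}=\rho^{-5}R^{-13/2}.
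\]

\emph{Step 4: the number of terms.} For a term which is not negligible we have $|u_b|\gtrsim R^2$, by Step 3 and \eqref{eq:VW}. By \eqref{eq:dual} and \eqref{eq:apriori},
\[
u_\pm=\pm u_b\omega^0_\pm+O^*(R\rho).
\]
Thus $u$ determines $\omega^0$ up to a sign and an error $O^*(\rho/R)$. This leaves $O^*(1)$ cells, which do not depend on $t$.

Next, $|u_\pm|=|u_b\pm u_a|+O(|u'|^2/R^2)$. Consequently,
\[
\tfrac12\big||u_+|-|u_-|\big|=|u_a|+O^*(\rho^2)=|k|t+O^*(\rho^2).
\]
For fixed $t$ this leaves $O^*(1)$ values of $k$, because $\rho^2\le R$. The first estimate follows. If $\rho=1$, then $1\le|k|\la1$, and $t$ is confined to a set of length $O^*(1)$. This gives the second estimate.
\end{proof}

\subsection{The Schr\"odinger group}
Insert \eqref{eq:mass} and Lemma~\ref{lem:sup} into \eqref{eq:test}. This gives $\Lambda_\rho\la\|e^{-(1/2-iR)L}\|_{p\to p}$, where
\begin{equation}\label{eq:Lambda}
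\Lambda_\rho=\frac{(\rho^{-5}R^{-1})^{1/2+\vt}}{\rho^{6\vt-3}\,(\rho^{-5}R^{-13/2})^{2\vt}}=\rho^{1/2-\vt}R^{12\vt-1/2}.
\end{equation}
Note that
\begin{equation}\label{eq:values}
\Lambda_{\sqrt R}=R^{10\vt+(3\vt-1/2)/2},\qquad R^\vt\Lambda_1=R^{10\vt+(3\vt-1/2)} .
\end{equation}
We combine the first identity with \eqref{eq:euclid} and take tensor powers. On $(N_{4,2})^n$ we obtain
\begin{equation}\label{eq:schr}
R^{s_1}\la\|e^{-(1/2-iR)L}\|_{p\to p}.
\end{equation}

Suppose that $e^{iL}(1+L)^{-s}$ is bounded on $L^p$. By dilation, $e^{iRL}(1+RL)^{-s}$ has the same norm. Analyticity of the heat semigroup gives $\|(1+RL)^se^{-L/2}\|_{p\to p}\lesssim R^s$. Hence $s\ge s_1$ by \eqref{eq:schr}. This proves Theorem~\ref{thm:main}(1).

The function $e^{-(1/2-iR)E}$ has $L^\infty_{s,\mathrm{sloc}}$ norm $O^*(R^s)$. So \eqref{eq:schr} also gives $\sM(p)\ge s_1$. This proves Theorem~\ref{thm:main}(2) for $\vt\le1/6$, where $s_1=s_2$.

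\subsection{Waves and multipliers}\label{sec:wave}
Let $\vt\ge1/6$. We work on $(N_{4,2})^n$ and superpose the test functions for different times. Put
\[
f=f_1\otimes f_{\sqrt R}^{\otimes(n-1)},\qquad\Psi_t=\Psi_{t,1}\otimes\Psi_{t,\sqrt R}^{\otimes(n-1)}.
\]
Let $\mathfrak m$ be the product over the $n$ factors of the right-hand sides of \eqref{eq:mass}. Let $\mathfrak b$ be the product of the corresponding bounds in Lemma~\ref{lem:sup}.

Fix a real function $0\ne\varphi\in C_c^\infty((1/2,1))$. For $c\in\R$ define
\[
h_c(t)=R^{-1/2}\varphi(t/R)\,e^{icR^2/t},\qquad H_c(E)=\int h_c(t)e^{itE}dt,
\]
and put $F_c(E)=e^{-E/2}H_c(E)$ and $\Xi_c=\int h_c(t)\Psi_t\,dt$.

Parseval's formula in the variables $c$ and $R^2/t$, together with \eqref{eq:mass}, gives
\begin{equation}\label{eq:parseval}
\int_\R\langle F_c(L)f,\Xi_c\rangle\,dc\sim\mathfrak m,\qquad\int_\R\|\Xi_c\|_2^2\,dc\sim\mathfrak m .
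\end{equation}
Use the second estimate of Lemma~\ref{lem:sup} in the first factor, and the first estimate in the others. This gives $\|\Xi_c\|_\infty\la R^{-1/2}\mathfrak b$.

The spectral support of $\Xi_c$ lies in $[1,\infty)$, because $a\ge1$ in the first factor. The phase of $H_c(E)$ has derivative $E-cR^2/t^2$. If $c\le1/8$, this phase is nonstationary for all $E\ge1$. If $c\ge R^\eps$, it is nonstationary for $E\le c/2$, while $e^{-E/2}$ is tiny for $E>c/2$. In both cases
\[
\sup_{E\ge1}|F_c(E)|\lesssim_MR^{-M}(1+|c|)^{-M}.
\]
So the first integral in \eqref{eq:parseval} may be restricted to $I=[1/8,R^\eps]$. H\"older's inequality now gives
\[
\mathfrak m\la\sup_{c\in I}\|F_c(L)\|_{p\to p}\,\|f\|_p\,\mathfrak m^{1/2-\vt}\,(R^{-1/2}\mathfrak b)^{2\vt}.
\]
By \eqref{eq:input}, \eqref{eq:Lambda} and \eqref{eq:values}, this means that
\begin{equation}\label{eq:final}
R^{s_2}=R^\vt\Lambda_1\Lambda_{\sqrt R}^{\,n-1}\la\sup_{c\in I}\|F_c(L)\|_{p\to p}.
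\end{equation}

For $c\in I$ and $E\ge0$, stationary phase with the large parameter $Rc$ gives
\[
H_c(cE)=R^{1/2}\int\varphi(\sigma)e^{iRc(\sigma E+1/\sigma)}d\sigma=c^{-1/2}e^{2iRc\sqrt E}\psi_c(E)+\mathcal E_c(E).
\]
Here $\psi_c$ lies in a bounded subset of $C_c^\infty([1/2,8])$, and all Schwartz seminorms of $\mathcal E_c$ are negligible.

It follows that $\|F_c\|_{L^\infty_{s,\mathrm{sloc}}}\la R^s$, so \eqref{eq:final} gives $\sM(p)\ge s_2$. Finally, suppose that $e^{i\sqrt L}(1+L)^{-s/2}$ is bounded on $L^p$. By dilation, $\|e^{2iRc\sqrt L}\psi_c(L)\|_{p\to p}\lesssim(Rc)^s$. Hence $\|F_c(L)\|_{p\to p}\la R^s$, and \eqref{eq:final} gives $s\ge s_2$. This completes the proof of Theorem~\ref{thm:main}.\qed

\end{document}
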